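\documentclass{amsart}

\usepackage{amssymb,mathtools}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\XS}{\mathcal{X}_{\mathcal{G}_{\mathcal{S}}}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\ov}{\overline}

\begin{document}

\title[On the \'etale covers of a curve]{On the number of rational points on the \'etale covers of a curve over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\X$ be any curve of genus $g\geqslant 2$ over $\F_q$. It is shown that $\X$ has an infinite tower of \'etale covers over $\F_q$ in which the number of rational points grows linearly with the genus if and only if $\X$ has a rational point. For fixed $g$ and $\varepsilon>0$, and large $q$, the ratio of points to genus can be made at least $\log q/(\log\log q)^{\varepsilon}$. Thus the order of magnitude in Serre's lower bound for Ihara's constant is nearly reached above every curve. In addition, most generalized Suzuki curves are shown to have an infinite class field tower over $\F_{q^2}$ in which all their rational points split.
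\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\noindent A central problem on algebraic curves over finite fields, with consequences for coding theory, is to find curves that have many rational points compared with their genus. For a curve $\Y$ of genus $g(\Y)$ over $\F_q$, the Hasse--Weil bound
\[
\N_q(\Y)\leqslant q+1+2g(\Y)q^{1/2}
\]
is far from sharp when the genus is large. The relevant quantity is then Ihara's constant
\[
A(q)\coloneqq\limsup_{g(\Y)\to\infty}\frac{\N_q(\Y)}{g(\Y)}.
\]
One has $A(q)\leqslant q^{1/2}-1$ \cite{DV}, with equality for square $q$ \cite{IHARA}. Serre proved that $A(q)\geqslant c\log q$ for an absolute constant $c>0$ \cite{SERRE}. Much more is known over non-prime fields \cite{BBGS}, but over prime fields no larger order of magnitude has been found. See \cite{BEELEN} for a survey.

\'Etale covers are a natural source of such curves, since their genus is as small as their degree allows. Voloch \cite{V} obtained \'etale covers with many points from curves whose rational points do not generate the group of rational points of the Jacobian. Borges and Coutinho \cite{BC} computed the L-polynomial of the generalized Suzuki curve and applied Voloch's method to it. Over a given field, this method yields finitely many covers of a given curve, and sometimes none.

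Infinite towers of \'etale covers with linearly many rational points are known above Shimura curves \cite{IHARA}, above curves built to have a class group of large rank \cite{LM}, \cite{NX}, \cite{SCHOOF}, \cite{SERRE}, and above the curves of Frey, Kani, and V\"olklein \cite{FKV}. Examples over $\mathbb{Q}$ were recently found by Keller and Pagano, and independently by Chenal (see \cite{KP}). In each of these works, the bottom curve is specially chosen. For an arbitrary curve $\X$ of genus $g\geqslant 3$, the Golod--Shafarevich theorem gives such a tower after an extension of the constant field that makes the $\ell$-torsion of the Jacobian rational. This produces no $\F_q$-rational points. Over $\F_q$ itself, Duursma, Poonen, and Zieve \cite[Lemma 3.1]{DPZ} observed that a rational point lifts to \'etale covers of arbitrarily large degree, but the number of rational points on their covers is bounded.

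The present work has two aims. The first is to determine exactly which curves have \'etale towers with linearly many rational points over their own field of definition. The second is to estimate how good these towers can be.

An \emph{\'etale tower} over a curve $\X$ of genus $g\geqslant2$ is an infinite sequence
\[
\X=\Z_0\longleftarrow\Z_1\longleftarrow\Z_2\longleftarrow\cdots
\]
of curves over $\F_q$ and \'etale $\F_q$-morphisms of degree greater than $1$. Its \emph{limit} is $\lim_i\N_q(\Z_i)/g(\Z_i)$. Define
\[
A(\X)\coloneqq\sup\big\{\text{limits of \'etale towers over }\X\big\}.
\]
Clearly $A(\X)\leqslant A(q)$, and $A(\X)=0$ if $\X$ has no rational point. The first theorem shows that there is no other obstruction.

\begin{theorem}\label{T1}
Let $\X$ be a curve of genus $g\geqslant 2$ over $\F_q$.
\begin{enumerate}
\item[\emph{1.}] $A(\X)>0$ if and only if $\X(\F_q)\neq\emptyset$. In this case,
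\[
A(\X)\geqslant\frac{3^{-6g}}{g-1}.
\]
\item[\emph{2.}] Let $P_1,\ldots,P_s$ be any closed points of $\X$. There exist an \'etale cover $\Y\to\X$, points $Q_i$ of $\Y$ above $P_i$ with $\deg Q_i=\deg P_i$, and an \'etale tower of Galois covers of $\Y$ in which $Q_1,\ldots,Q_s$ split completely.
\end{enumerate}
\end{theorem}

The second theorem shows that Serre's bound can almost be proved using only the \'etale covers of one arbitrary curve.

\begin{theorem}\label{T2}
Let $g\geqslant 2$ and $\varepsilon>0$. If $q$ is sufficiently large in terms of $g$ and $\varepsilon$, then every curve $\X$ of genus $g$ over $\F_q$ satisfies
\[
A(\X)\geqslant\frac{\log q}{(\log\log q)^{\varepsilon}}.
\]
\end{theorem}

For the curves of \cite{BC}, viewed over $\F_{q^2}$, the intermediate cover $\Y$ is not needed. The finitely many covers of \cite[Corollary 6.4]{BC} can therefore be replaced by an infinite tower.

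\begin{theorem}\label{T3}
Let $p$ be odd, $q_0=p^t$, and $q=p^{2t-1}$, where $p^{t-1}\geqslant 5$. Let $\XS$ be the nonsingular model of
\[
Y^q-Y=X^{q_0}(X^q-X).
\]
Over $\F_{q^2}$, the curve $\XS$ has an \'etale tower of Galois covers of $2$-power degree in which all its $q^2+1$ rational points split completely. The limit of this tower exceeds $2p^{t-1}$.
\end{theorem}

The main new ingredient is Proposition \ref{P:rank}. It states that the pullback of $\X$ under multiplication by $\ell^k$ on its Jacobian has a class group of $\ell$-rank at least $\frac12\ell^{(2g-1)k-2g}$, even if $\ell$ does not divide the class number of $\X$. Pullbacks of this kind appear in \cite{DPZ}, and the $\ell$-adic convergence of Frobenius eigenvalues in such towers was studied in \cite{ASVIN}. The passage from a large rank to an infinite tower is the method of Serre and Schoof \cite{SCHOOF}, \cite{SERRE}. The proof of Theorem \ref{T2} also uses the idea of cutting a tower by Frobenius elements of large depth, which is due to Hajir, Maire, and Ramakrishna \cite{HMR}.

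Section \ref{S2} collects the results quoted from the literature. Theorems \ref{T1}, \ref{T2}, and \ref{T3} are established in Sections \ref{S3}, \ref{S4}, and \ref{S5}. Section \ref{S6} gives some consequences and describes the limits of the results.

\begin{center}
\textbf{Notation}
\end{center}

\begin{itemize}
\item $q$ is a power of a prime $p$, and $\ell$ is a prime different from $p$.
\item $\Phi$ is the generator $x\mapsto x^q$ of $\mathrm{Gal}(\ov{\F_q}/\F_q)$.
\item Curves are projective, nonsingular, and geometrically irreducible. An \emph{\'etale cover} is a finite \'etale $\F_q$-morphism between curves. For a \emph{Galois cover}, all deck transformations are defined over $\F_q$.
\item For a curve $\Y$ over $\F_q$, $\ov{\Y}$ is its base change to $\ov{\F_q}$, $J_\Y$ is its Jacobian, $J_\Y[n]$ is the $n$-torsion of $J_\Y(\ov{\F_q})$, and $\N_q(\Y)=\#\Y(\F_q)$.
\item For a finite abelian group $B$, $d_\ell(B)\coloneqq\dim_{\F_\ell}B/\ell B$.
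\item For a pro-$\ell$ group $G$, $d(G)$ and $r(G)$ are the numbers of generators and relations in a minimal presentation. Subgroups are closed.
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{S2}

\subsection{\'Etale Covers and Towers}

Let $\Y$ be a curve of genus at least $2$. If $\Z\to\Y$ is an \'etale cover of degree $n$, then
\[
g(\Z)-1=n(g(\Y)-1)\qquad\text{and}\qquad\N_q(\Z)\leqslant n\N_q(\Y).
\]
Hence $\N_q/(g-1)$ does not increase along an \'etale tower, and the limit of the tower exists. If $\Y$ is an \'etale cover of $\X$, and $s$ rational points of $\Y$ split completely in an \'etale tower over $\Y$, then
\begin{equation}\label{E:limit}
A(\X)\geqslant A(\Y)\geqslant\frac{s}{g(\Y)-1}.
\end{equation}

The fundamental groups of $\Y$ fit into an exact sequence
\[
1\longrightarrow\pi_1(\ov\Y)\longrightarrow\pi_1(\Y)\longrightarrow\mathrm{Gal}(\ov{\F_q}/\F_q)\longrightarrow1.
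\]
An element of $\pi_1(\Y)$ has \emph{degree one} if it maps to $\Phi$. A finite quotient of $\pi_1(\Y)$ onto which $\pi_1(\ov\Y)$ surjects defines a Galois \'etale cover of $\Y$. A closed point splits completely in this cover exactly when its Frobenius elements have trivial image.

\begin{theorem}[{\cite[Exp.~XIII, 2.12]{SGA1}, \cite[Section 9]{MILNEJ}}]\label{T:pi1}
The maximal pro-$\ell$ quotient of $\pi_1(\ov\Y)$ has a presentation with $2g(\Y)$ generators and one relation. Its maximal elementary abelian quotient is $\Phi$-equivariantly isomorphic to $J_\Y[\ell]$. Further, if $\Y$ is embedded in $J_\Y$ by a divisor of degree one, then its pullback under a separable isogeny onto $J_\Y$ is geometrically irreducible.
\end{theorem}

\subsection{Cohomology Modulo $\ell$}

As $\Phi$-modules,
\begin{equation}\label{E:coh}
\begin{gathered}
H^0(\ov\Y,\F_\ell)=\F_\ell,\qquad H^1(\ov\Y,\F_\ell)=\mathrm{Hom}(J_\Y[\ell],\F_\ell),\\
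H^2(\ov\Y,\F_\ell)=\F_\ell(-1),
\end{gathered}
\end{equation}
where $\Phi$ acts on $\F_\ell(-1)$ as $q^{-1}$; see \cite{MILNE}. An operator and its transpose have fixed spaces of equal dimension, so
\begin{equation}\label{E:rank}
d_\ell(J_\Y(\F_q))=\dim\ker\big(\Phi-1\mid H^1(\ov\Y,\F_\ell)\big).
\end{equation}

A finite $\F_\ell[\pi_1(\Y)]$-module $U$ defines a locally constant sheaf on $\Y$, and $H^i(\ov\Y,U)=0$ for $i>2$. If $\pi_1(\ov\Y)$ acts trivially on $U$, then
\begin{equation}\label{E:tensor}
H^i(\ov\Y,U)=H^i(\ov\Y,\F_\ell)\otimes U
\end{equation}
as $\Phi$-modules.

\subsection{Pro-$\ell$ Groups}

If a pro-$\ell$ group $G$ has a presentation with $a$ generators and $b$ relations, then the five-term exact sequence in cohomology gives
\begin{equation}\label{E:def}
r(G)-d(G)\leqslant b-a.
\end{equation}

Let $G=D_1(G)\supseteq D_2(G)\supseteq\cdots$ be the Zassenhaus filtration: $x\in D_n(G)$ when $x-1$ lies in the $n$-th power of the augmentation ideal of $\F_\ell[[G]]$. The subgroup $D_2(G)$ is the Frattini subgroup, and a surjection $G\to G'$ maps $D_n(G)$ onto $D_n(G')$.

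\begin{theorem}[{Golod--Shafarevich, Vinberg; see \cite[Section 1.2]{HMR}}]\label{T:GS}
Let $F$ be a free pro-$\ell$ group of rank $\delta$, and let $\rho_i\in D_{n_i}(F)$, with $n_i\geqslant2$, for $i=1,\ldots,r$. If
\[
1-\delta\tau+\sum_{i=1}^{r}\tau^{n_i}\leqslant 0
\]
for some $0<\tau<1$, then the quotient of $F$ by the normal subgroup generated by $\rho_1,\ldots,\rho_r$ is infinite.
\end{theorem}

\begin{theorem}[{Lazard; see \cite{MRT}}]\label{T:Lazard}
For $F$ as above,
\[
\dim_{\F_\ell}D_j(F)/D_{j+1}(F)=\sum_{\ell^a\mid j}w(j/\ell^a),
\qquad\text{where}\quad
w(i)\coloneqq\frac1i\sum_{u\mid i}\mu(u)\delta^{i/u}.
\]
\end{theorem}

Here $w(i)\leqslant\delta^i/i$, because $iw(i)$ counts the aperiodic words of length $i$ in $\delta$ letters.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{T1}}\label{S3}

Fix a curve $\X$ of genus $g\geqslant2$, and write $J\coloneqq J_\X$ and $V\coloneqq J[\ell]$. Let $e$ be the order of $\Phi$ on $V$. For a positive integer $n$, let $n_\ell$ be the largest power of $\ell$ dividing $n$. The argument is divided into steps.

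\subsection{The Covers $\X_k$}\label{SS:covers}

By F.~K.~Schmidt's theorem, $\X$ has a rational divisor $D$ of degree one. Embed $\X$ in $J$ by $P\mapsto[P-D]$. For $k\geqslant1$, let $\X_k\subseteq J$ be the inverse image of $\X$ under multiplication by $\ell^k$. By Theorem \ref{T:pi1}, $\X_k\to\X$ is an \'etale cover of degree $\ell^{2gk}$, and thus
\begin{equation}\label{E:genus}
g(\X_k)-1=(g-1)\ell^{2gk}.
\end{equation}

Put $B\coloneqq J[\ell^k]$. A geometric fibre of $\X_k\to\X$ has the form $y_0+B$. The group $\pi_1(\ov\X)$ acts transitively on it by translations, so some $\varphi\in\pi_1(\X)$ of degree one fixes $y_0$. Then $\varphi(y_0+b)=y_0+\Phi(b)$ for all $b\in B$. Consequently, the direct image of the constant sheaf $\F_\ell$ corresponds to the group algebra
\[
R\coloneqq\F_\ell[B],
\]
on which $\pi_1(\ov\X)$ acts by multiplication by elements of $B$, and $\varphi$ acts by the ring automorphism induced by $\Phi$. In particular,
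\[
H^i(\ov{\X_k},\F_\ell)=H^i(\ov\X,R).
\]

Let $I$ be the augmentation ideal of $R$. Its powers are $\pi_1(\X)$-stable. Since $R\cong\F_\ell[x_1,\ldots,x_{2g}]/(x_1^{\ell^k},\ldots,x_{2g}^{\ell^k})$, with $I=(x_1,\ldots,x_{2g})$,
\begin{equation}\label{E:length}
I^{c}=0\qquad\text{for }c\coloneqq2g\ell^k.
\end{equation}
The group $\pi_1(\ov\X)$ acts trivially on each $I^j/I^{j+1}$. Moreover, $I/I^2\cong B/\ell B\cong V$ as $\Phi$-modules, so $I^j/I^{j+1}$ is a quotient of $V^{\otimes j}$.

\subsection{The Multiplicity of the Eigenvalue $1$}

For a finite $\F_\ell[\Phi]$-module $W$, let $m_n(W)$ be the multiplicity of $1$ as a root of the characteristic polynomial of $\Phi^n$ on $W$. This number is additive in exact sequences. Set
\[
\epsilon_n\coloneqq\begin{cases}1,&\text{if }q^n\equiv1\pmod\ell,\\0,&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{L:euler}
One has
\[
m_1\big(H^1(\ov{\X_k},\F_\ell)\big)=m_1(V)+\sum_{\mathcal O}|\mathcal O|_\ell\,\big(m_{|\mathcal O|}(V)-1-\epsilon_{|\mathcal O|}\big),
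\]
where $\mathcal O$ runs over the orbits of $\Phi$ on $B\setminus\{0\}$.
\end{lemma}

\begin{proof}
The long exact sequences for the filtration of $R$ by the powers of $I$, together with \eqref{E:tensor}, give
\begin{align*}
\sum_i(-1)^im_1\big(H^i(\ov{\X_k},\F_\ell)\big)
&=\sum_{i,j}(-1)^im_1\big(H^i(\ov\X,\F_\ell)\otimes I^j/I^{j+1}\big)\\
&=\sum_i(-1)^im_1\big(H^i(\ov\X,\F_\ell)\otimes R\big).
\end{align*}
In the last line, $R$ is regarded only as a $\Phi$-module. As such, it is the direct sum of the permutation modules $\F_\ell[\mathcal O]$ of the orbits of $\Phi$ on $B$.

If $|\mathcal O|=n$, then the characteristic polynomial of $\Phi$ on $W\otimes\F_\ell[\mathcal O]$ is $\det(T^n-\Phi^n\mid W)$. Since $1$ is a root of $T^n-1\in\F_\ell[T]$ of multiplicity $n_\ell$,
\[
m_1(W\otimes\F_\ell[\mathcal O])=n_\ell\,m_n(W).
\]
By \eqref{E:coh}, the orbit $\mathcal O$ therefore contributes $n_\ell(1-m_n(V)+\epsilon_n)$ to the alternating sum. In particular, the orbit $\{0\}$ contributes $1-m_1(V)+\epsilon_1$. On the other hand, \eqref{E:coh} applied to $\X_k$ shows that the whole sum equals $1-m_1(H^1(\ov{\X_k},\F_\ell))+\epsilon_1$.
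\end{proof}

\begin{lemma}\label{L:mult}
$m_1\big(H^1(\ov{\X_k},\F_\ell)\big)\geqslant(2g-2)\,e_\ell\,\ell^{2g(k-1)}$.
\end{lemma}

\begin{proof}
First, every term in Lemma \ref{L:euler} is non-negative. Indeed, let $\mathcal O\subseteq B\setminus\{0\}$ have length $n$. A suitable multiple of an element of $\mathcal O$ is a nonzero vector of $V$ fixed by $\Phi^n$, so $m_n(V)\geqslant1$. If $\epsilon_n=1$, then $\Phi^n$ preserves the Weil pairing on $V$, which is alternating and non-degenerate. The generalized eigenspace for $1$ is orthogonal to the complementary subspace on which $\Phi^n-1$ is invertible. It is thus non-degenerate and has even dimension, so $m_n(V)\geqslant2$.

Now consider the orbits whose length $n$ is divisible by $e$. For these, $m_n(V)=2g$. Since $\Phi^e$ is trivial on $B/\ell B$, it has $\ell$-power order on $B$. Hence $n/e$ is a power of $\ell$, and $n_\ell=ne_\ell/e$. Such an orbit contributes at least $(2g-2)ne_\ell/e$, that is, at least $(2g-2)e_\ell/e$ for each of its elements.

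It remains to count these elements. Choose $v\in V$ whose annihilator in $\F_\ell[T]$ is generated by the minimal polynomial of $\Phi$ on $V$. Then $v\neq0$, and the orbit of $v$ has length $e$. There are $e\,\ell^{2g(k-1)}$ elements $b\in B$ such that $\ell^{k-1}b$ belongs to this orbit. Each of them is nonzero and has an orbit of length divisible by $e$.
\end{proof}

\subsection{The $\ell$-Rank of $J_{\X_k}(\F_q)$}

To turn generalized eigenvectors into eigenvectors, the Jordan blocks must be shown to be short.

\begin{lemma}\label{L:jordan}
$(\Phi^e-1)^{c}=0$ on $H^1(\ov{\X_k},\F_\ell)$.
\end{lemma}

\begin{proof}
Filter $H^1(\ov\X,R)$ by the images of the groups $H^1(\ov\X,I^j)$. By \eqref{E:length}, this filtration has at most $c$ steps. Its $j$-th graded piece is a subquotient of
\[
H^1(\ov\X,I^j/I^{j+1})=\mathrm{Hom}(V,\F_\ell)\otimes I^j/I^{j+1},
\]
and hence of $\mathrm{Hom}(V,\F_\ell)\otimes V^{\otimes j}$. So $\Phi^e$ acts trivially on every graded piece.
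\end{proof}

\begin{proposition}\label{P:rank}
For every prime $\ell\neq p$ and every $k\geqslant1$,
\[
d_\ell\big(J_{\X_k}(\F_q)\big)\geqslant\frac{g-1}{g}\,\ell^{(2g-1)k-2g}.
\]
\end{proposition}

\begin{proof}
In $\F_\ell[T]$, the polynomial $T^e-1$ is the product of $(T-1)^{e_\ell}$ and a polynomial that does not vanish at $1$. By Lemma \ref{L:jordan}, the Jordan blocks of $\Phi$ on $H^1(\ov{\X_k},\F_\ell)$ with eigenvalue $1$ therefore have size at most $ce_\ell$. By Lemma \ref{L:mult}, the number of these blocks is at least
\[
\frac{(2g-2)\,e_\ell\,\ell^{2g(k-1)}}{2g\ell^k\,e_\ell}=\frac{g-1}{g}\,\ell^{(2g-1)k-2g}.
\]
This number equals $d_\ell(J_{\X_k}(\F_q))$ by \eqref{E:rank}.
\end{proof}

\subsection{Class Field Towers}\label{SS:cft}

Let $\Y$ be a curve of genus at least $2$, and fix $\psi\in\pi_1(\Y)$ of degree one. For a finite set $S$ of closed points of $\Y$, let $G_S$ be the largest pro-$\ell$ quotient of $\pi_1(\Y)$ in which $\psi$ and the Frobenius elements at the points of $S$ become trivial.

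The group $\pi_1(\Y)$ is the semidirect product of $\pi_1(\ov\Y)$ and the subgroup generated by $\psi$. Hence $\pi_1(\ov\Y)$ surjects onto $G_S$, and each finite quotient of $G_S$ defines a Galois \'etale cover of $\Y$ in which $S$ splits completely. If $G_S$ is infinite, a strictly decreasing sequence of open normal subgroups gives an \'etale tower of such covers.

The next lemma is a form of the usual criterion \cite{SCHOOF}, \cite{SERRE}. A proof is included because the bound on the relations is needed again in Section \ref{S4}.

\begin{lemma}\label{L:cft}
Let $d\coloneqq d_\ell(J_\Y(\F_q))$ and $s\coloneqq\#S$.
\begin{enumerate}
\item[$1.$] $d(G_\emptyset)=d$, $d(G_S)\geqslant d-s$, and $r(G_S)\leqslant d(G_S)+s+1$.
\item[$2.$] $G_S$ is infinite if $d(G_S)\geqslant2+2\sqrt{s+2}$. This holds whenever $d\geqslant2s+5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_1,\ldots,x_{2g(\Y)}$ be the generators in Theorem \ref{T:pi1}. A presentation of $G_\emptyset$ is obtained by adding the $2g(\Y)$ relations $\psi x_i\psi^{-1}=x_i$ to the one given there. The Frattini quotient of $G_\emptyset$ is $J_\Y[\ell]/(\Phi-1)J_\Y[\ell]$, which has dimension $d$. The group $G_S$ is obtained by adding $s$ further relations. The first statement now follows from \eqref{E:def}.

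Write $\delta=d(G_S)$. If $\delta\geqslant2+2\sqrt{s+2}$, then $r(G_S)\leqslant\delta+s+1\leqslant\delta^2/4$. Theorem \ref{T:GS} then applies to a minimal presentation, with $\tau=2/\delta$. Finally, $d\geqslant2s+5$ implies $\delta\geqslant s+5\geqslant2+2\sqrt{s+2}$.
\end{proof}

\subsection{Conclusion}

If $\X(\F_q)=\emptyset$, then no cover of $\X$ has a rational point, and $A(\X)=0$. Otherwise, take $D$ to be a rational point, so that $0\in\X_k(\F_q)$ for all $k$. Let $\ell\in\{2,3\}$ be different from $p$, and let $\Y=\X_3$. By Proposition \ref{P:rank},
\[
d_\ell(J_\Y(\F_q))\geqslant\tfrac12\ell^{4g-3}\geqslant16.
\]
Thus Lemma \ref{L:cft} applies with $S=\{0\}$. From \eqref{E:limit} and \eqref{E:genus}, $A(\X)\geqslant\ell^{-6g}/(g-1)$, which proves part 1.

For part 2, let $f_i=\deg P_i$, and choose a prime $\ell\neq p$ dividing none of the numbers $\#J(\F_{q^{f_i}})$. Let $x_i\in\X(\F_{q^{f_i}})$ be a geometric point of $P_i$. Multiplication by $\ell^k$ is bijective on $J(\F_{q^{f_i}})$, so $x_i=\ell^ky_i$ for some $y_i\in\X_k(\F_{q^{f_i}})$. The closed point $Q_i$ of $\X_k$ defined by $y_i$ lies above $P_i$ and has degree $f_i$. By Proposition \ref{P:rank}, $d_\ell(J_{\X_k}(\F_q))\geqslant2s+5$ for large $k$. Lemma \ref{L:cft}, applied to $\Y=\X_k$ and $S=\{Q_1,\ldots,Q_s\}$, gives the required tower. \qed

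%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{T2}}\label{S4}

Many more points can be split than Lemma \ref{L:cft} allows, provided that their Frobenius elements lie deep in the Zassenhaus filtration. For integers $\delta,n\geqslant2$, put
\[
f(\delta,n)\coloneqq\frac{3\delta^{n-1}}{n-1}.
\]

\subsection{Deep Relations}

\begin{lemma}\label{L:deep}
Let $n\geqslant2$, and let $G$ be a pro-$\ell$ group with $d(G)=\delta\geqslant14n$ and $r(G)\leqslant3\delta$.
\begin{enumerate}
\item[$1.$] $\log_\ell[G:D_n(G)]\leqslant f(\delta,n)$.
\item[$2.$] If $s\leqslant\delta^n/(6n)$, then any $s$ elements of $D_n(G)$ generate a normal subgroup of infinite index in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\delta\geqslant28$, Theorem \ref{T:Lazard} gives
\[
\dim D_j(G)/D_{j+1}(G)\leqslant\frac{\delta^j}{j}+\sum_{1\leqslant i\leqslant j/2}\delta^i\leqslant\frac{\delta^j}{j}+2\delta^{j/2}\leqslant\frac{2\delta^j}{j}.
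\]
Consecutive terms of the sequence $\delta^j/j$ have ratio at least $14$. The sum of the above bounds over $j<n$ is therefore at most $\frac{28}{13}\delta^{n-1}/(n-1)\leqslant f(\delta,n)$.

For the second statement, take $\tau=(1+1/n)/\delta$. Since $(1+1/n)^2\leqslant9/4$ and $(1+1/n)^n<3$,
\[
1-\delta\tau+3\delta\tau^2+s\tau^n\leqslant-\frac1n+\frac{27}{4\delta}+\frac1{2n}<0.
\]
The $s$ elements lift to $D_n$ of the free group in a minimal presentation of $G$, so Theorem \ref{T:GS} applies.
\end{proof}

\subsection{Choice of the Parameters}

In the rest of this section, $q$ is large in terms of $g$, and the constants implied by $\ll$ and $\gg$ depend only on $g$. Let $\ell\in\{2,3\}$ be different from $p$, and set
\[
L\coloneqq\tfrac14\log_\ell q.
\]
Let $k$ be the least positive integer with $\ell^{(2g-1)k-2g}\geqslant56\log_2L$. Put $\Y=\X_k$ and $d=d_\ell(J_\Y(\F_q))$. By the minimality of $k$, Proposition \ref{P:rank}, and \eqref{E:genus},
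\begin{equation}\label{E:sizes}
\ell^k\ll(\log L)^{1/(2g-1)},\qquad 28\log_2L\leqslant d\leqslant2g(\Y)\ll(\log L)^2.
\end{equation}

\begin{lemma}\label{L:param}
There exist integers $n\geqslant2$ and $\delta$ such that
\[
14n\leqslant d/2\leqslant\delta\leqslant d\qquad\text{and}\qquad L/2\leqslant f(\delta,n)\leqslant L.
\]
\end{lemma}

\begin{proof}
Let $\delta_0=\lceil d/2\rceil$. By \eqref{E:sizes}, $f(\delta_0,2)\leqslant L$. Let $n\geqslant2$ be the largest integer with $f(\delta_0,n)\leqslant L$. Then $2^n\leqslant f(\delta_0,n)\leqslant L$, so $14n\leqslant d/2$.

On the other hand, $L<f(\delta_0,n+1)\leqslant3d^n$, and \eqref{E:sizes} yields $n\gg\log L/\log\log L$. In particular, $(3/2)^n\geqslant d$. Since $\delta_0\leqslant2d/3$, it follows that $\delta_0^n\leqslant d^{n-1}$, and hence
\[
f(d,n)\geqslant f(\delta_0,n+1)>L.
\]
Thus some $\delta$ with $\delta_0\leqslant\delta<d$ satisfies $f(\delta,n)\leqslant L<f(\delta+1,n)$. Finally, $f(\delta+1,n)/f(\delta,n)=(1+1/\delta)^{n-1}<2$, because $\delta\geqslant14n$.
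\end{proof}

\subsection{Conclusion}

Consider the group $G_\emptyset$ attached to $\Y$ in Subsection \ref{SS:cft}. By Lemma \ref{L:cft}, it has a minimal presentation with $d$ generators and at most $d+1$ relations. Let $G$ be the quotient obtained by setting $d-\delta$ of these generators equal to $1$. Then $d(G)=\delta$ and $r(G)\leqslant d+1\leqslant3\delta$, so Lemma \ref{L:deep} applies to $G$. Put
\[
s\coloneqq\left\lfloor\frac{dL}{144}\right\rfloor.
\]
By Lemma \ref{L:param},
\[
\frac{\delta^n}{6n}=\frac{n-1}{18n}\,\delta f(\delta,n)\geqslant\frac1{36}\cdot\frac d2\cdot\frac L2\geqslant s.
\]

Let $\Z\to\Y$ be the Galois \'etale cover with group $H=G/D_n(G)$. Then $|H|\leqslant\ell^L=q^{1/4}$ and $g(\Z)\leqslant|H|\,g(\Y)$. By the Hasse--Weil lower bound for $\Z$, the number of rational points of $\Y$ that split completely in $\Z$ is
\[
\frac{\N_q(\Z)}{|H|}\geqslant q^{3/4}-2g(\Y)q^{1/2}\geqslant s.
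\]
Choose $s$ of these points. Their Frobenius elements lie in $D_n(G)$. By Lemma \ref{L:deep}, the quotient of $G$ by the normal subgroup that they generate is infinite. Hence the chosen points split completely in an \'etale tower over $\Y$. Now \eqref{E:limit}, \eqref{E:genus}, Proposition \ref{P:rank}, and \eqref{E:sizes} give
\begin{equation}\label{E:final}
A(\X)\geqslant\frac{s}{(g-1)\ell^{2gk}}\gg\frac{L}{\ell^k}\gg\frac{\log q}{(\log\log q)^{1/(2g-1)}}.
\end{equation}

Given $\varepsilon>0$, choose $j$, depending only on $g$ and $\varepsilon$, such that $2g(\X_j)-1>1/\varepsilon$ for both $\ell=2$ and $\ell=3$. The genus of $\X_j$ is bounded in terms of $g$ and $\varepsilon$, and $A(\X)\geqslant A(\X_j)$. Applying \eqref{E:final} to $\X_j$ in place of $\X$ proves the theorem. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{T3}}\label{S5}

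The quadratic constant field extension is exploited here as in \cite{LM}, \cite{NX}, \cite{V}. Let $J$ be the Jacobian of $\XS$, and let $\Phi$ also denote its $q$-Frobenius endomorphism. The curve $\XS$ has genus $g=q_0(q-1)/2$. By \cite[Theorems 1.1 and 1.2]{BC},
\[
\N_q(\XS)=\N_{q^2}(\XS)=q^2+1,
\]
and the L-polynomial of $\XS$ over $\F_q$ is divisible by $(qT^2-\eta)^{g/p}$, where $\eta=(-1)^{(p-1)/2}$. Put $S\coloneqq\XS(\F_q)=\XS(\F_{q^2})$, and embed $\XS$ in $J$ using a point of $S$.

The isogeny $\Phi+1$ of $J$ is separable, and its kernel $K$ is contained in $J(\F_{q^2})$. By Theorem \ref{T:pi1}, the pullback of $\XS$ under $\Phi+1$ is a Galois \'etale cover over $\F_{q^2}$ with group $K$. If $x\in S$ and $(\Phi+1)y=x$, then
\[
(\Phi^2-1)y=(\Phi-1)x=0.
\]
Hence $S$ splits completely in this cover. Form the group $G_S$ of Subsection \ref{SS:cft} over $\F_{q^2}$, with $\ell=2$ and with $\psi$ a Frobenius element at a point of $S$. Then $G_S$ surjects onto $K/2K$, so
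\[
d(G_S)\geqslant d_2(K)=\dim_{\F_2}\ker\big(\Phi+1\mid J[2]\big).
\]

The Frobenius endomorphism is semisimple \cite{TATE}. The above factor of the L-polynomial thus gives an abelian subvariety $E\subseteq J$ over $\F_q$, of dimension at least $g/p$, on which $\Phi^2=\eta q$. Since $q$ is odd, $(\Phi+1)^2=0$ on $E[2]$. The kernel of $\Phi+1$ therefore has at least half the dimension of $E[2]$. As $p^{t-1}\geqslant5$ and $q\geqslant125$,
\[
d(G_S)\geqslant\frac gp=\frac{p^{t-1}(q-1)}{2}\geqslant\frac{5(q-1)}{2}\geqslant2q+3\geqslant2+2\sqrt{q^2+3}.
\]
By Lemma \ref{L:cft}, $G_S$ is infinite. The resulting tower has limit
\[
\frac{q^2+1}{g-1}>\frac{2q}{q_0}=2p^{t-1}.
\]
This completes the proof. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications, Examples, and Remarks}\label{S6}

For rational points, the cover $\Y$ in Theorem \ref{T1} can be specified in terms of the class number alone.

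\begin{corollary}\label{C:all}
Let $\X$ be a curve of genus $g\geqslant2$ over $\F_q$, and let $h=\#J_\X(\F_q)$. Suppose that $\ell\nmid ph$ and
\[
\ell^{(2g-1)k-2g}\geqslant4\N_q(\X)+10.
\]
Then $\X_k(\F_q)\to\X(\F_q)$ is a bijection, and $\X_k$ has an \'etale tower of Galois covers of $\ell$-power degree in which all its rational points split completely.
\end{corollary}

\begin{proof}
Multiplication by $\ell^k$ permutes $J_\X(\F_q)$, which gives the bijection. By Proposition \ref{P:rank}, $d_\ell(J_{\X_k}(\F_q))\geqslant2\N_q(\X_k)+5$. Now apply Lemma \ref{L:cft}.
\end{proof}

\begin{example}
For $p=7$ and $t=1$, the curve $\XS$ has genus $21$, $50$ rational points, and class number $2^{10}\cdot911^7$ \cite[Example 6.2]{BC}. \'Etale covers of degree $2$, $4$, and $8$ over $\F_7$ are constructed there. Corollary \ref{C:all} applies with $\ell=3$ and $k=2$. Thus $\XS$ has an infinite \'etale tower over $\F_7$ in which, above each of the $50$ points, the proportion of rational points in the fibre stays bounded away from zero.
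\end{example}

The analogue of the Brauer--Siegel theorem would say that $\log_q\#J_\Z(\F_q)$ is asymptotic to $g(\Z)$. It fails for the \'etale covers of every curve of genus at least $2$, including curves without rational points.

\begin{corollary}
Every curve of genus $g\geqslant2$ over $\F_q$ has an \'etale tower $(\Z_i)$ such that
\[
\lim_{i\to\infty}\frac{\log_q\#J_{\Z_i}(\F_q)}{g(\Z_i)}>1.
\]
\end{corollary}

\begin{proof}
In any tower, the number of closed points of degree $n$ divided by the genus tends to a limit $\beta_n$, and the limit in the statement equals
\[
1+\sum_{n\geqslant1}\beta_n\log_q\frac{q^n}{q^n-1};
\]
see \cite{TV}. Part 2 of Theorem \ref{T1}, applied to any closed point $P$, gives a tower with $\beta_{\deg P}>0$.
\end{proof}

\begin{remark}
Among covers whose geometric monodromy group is an $\ell$-group, which include all those used for Theorem \ref{T1}, a loss exponential in $g$ cannot be avoided when $\Phi$ acts irreducibly on $V=J_\X[\ell]$.

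To see this, let $\Z\to\X$ be such a cover of degree greater than $1$. The image of $\pi_1(\ov\Z)$ in $V$ is proper and $\Phi$-stable, hence zero. So $\Z\to\X$ factors through a cover $\mathcal W\to\X$ of degree $\ell^{2g}$ whose geometric fibres are torsors under $V$. On the fibre above a rational point, Frobenius acts as an affine map with linear part $\Phi$, and thus has exactly one fixed point. Therefore $\N_q(\mathcal W)=\N_q(\X)$, and
\[
\frac{\N_q(\Z)}{g(\Z)-1}\leqslant\ell^{-2g}\,\frac{\N_q(\X)}{g-1}.
\]
The same argument shows that no rational point of $\X$ splits completely in $\Z$. This is why the construction begins with a non-Galois step.
\end{remark}

\begin{remark}
The theorems above do not improve the known lower bounds for $A(q)$ itself. Two questions are also left open: whether the factor $(\log\log q)^{\varepsilon}$ in Theorem \ref{T2} can be replaced by a constant depending on $g$, and which curves have a tower with positive limit that is Galois over the bottom curve, as in \cite{FKV}.
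\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
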